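\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Havet--Thomass\'e conjecture for large trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Havet and Thomass\'e conjectured that an oriented tree with $n$ vertices and $k$ leaves appears in every tournament with $n+k-1$ vertices. Benford and Montgomery proved this up to an error of $o(n)$, and Liu and Gao recently proved it when $k$ is at most a small constant fraction of $n$. We settle the remaining range of $k$ for large $n$, so that the conjecture holds for every sufficiently large tree. More precisely, for large $n$, we show that $n+k-2$ vertices suffice unless the tree is an in-star or an out-star. This is best possible for every $k$.
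\end{abstract}

\section{Introduction}

How large must a tournament be before it is forced to contain a given oriented tree? For an oriented forest $F$, let $u(F)$ be the least $N$ such that $F$ appears in every $N$-vertex tournament. Sumner conjectured in 1971 that $u(T)\le 2n-2$ for each oriented tree $T$ with $n\ge2$ vertices. Equality holds for the \emph{out-star} and the \emph{in-star}, whose edges all point away from, or all towards, a single vertex. H\"aggkvist and Thomason~\cite{HT} found the first linear bound. After several improvements, including~\cite{ES,DH}, the best bound valid for all $n$ is $\lceil(18n-23)/7\rceil$, due to Ai and Lian~\cite{AL}. For large $n$, the conjecture is a theorem of K\"uhn, Mycroft and Osthus~\cite{KMO}.

Paths need far less room than stars: Thomason~\cite{Th} showed that $n+1$ vertices are always enough. Havet and Thomass\'e (see~\cite{Ha}) proposed a strengthening of Sumner's conjecture which interpolates between these extremes, namely that
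\[
u(T)\le n+k-1
\]
whenever $T$ has $n\ge 2$ vertices and $k$ leaves. Dross and Havet~\cite{DH} proved this for arborescences. For general trees, $u(T)-n$ was bounded by $2^{O(k^3)}$ in~\cite{HT}, by $O(k^2)$ in~\cite{DH}, and by $O(k)$ by Benford and Montgomery~\cite{BM1}, who also obtained the bound $k-2$ when $n$ is large in terms of $k$.

Two later results come closest to the conjecture. Benford and Montgomery~\cite{BM2} proved its asymptotic form, $u(T)\le n+k+o(n)$. Very recently, Liu and Gao~\cite{LG} proved that $u(T)\le n+k-2$ if $n\ge Ck$, for an absolute constant $C$. In this paper, we remove the error term for all $k$.

\begin{theorem}\label{thm:main}
There exists $n_0$ such that every oriented tree $T$ with $n\ge n_0$ vertices and $k$ leaves satisfies $u(T)\le n+k-1$. Moreover, $u(T)\le n+k-2$ unless $T$ is an in-star or an out-star.
\end{theorem}

The second bound is attained for each $2\le k\le n-1$, by a well-known example (see~\cite{BM1}). Let $T$ be a directed path on $n-k+1$ vertices with $k-1$ out-leaves added at its last vertex. Take a regular tournament on $2k-3$ vertices, and add $n-k$ vertices which each send an edge to all of them. In a copy of $T$, the last vertex of the path, and hence the whole path, would have to lie among the $n-k$ added vertices. Thus, for large $n$, Theorem~\ref{thm:main} determines the maximum of $u(T)$ for every number of leaves. It leaves the Havet--Thomass\'e conjecture open for finitely many trees, and we do not compute $n_0$.

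Theorem~\ref{thm:main} follows by combining the theorem of Liu and Gao with the next result, whose proof occupies this paper.

\begin{theorem}\label{thm:many}
For each $\varepsilon>0$, there exists $n_0$ such that the following holds. If $T$ is an oriented tree with $n\ge n_0$ vertices and $k\ge\varepsilon n$ leaves, and $T$ is neither an in-star nor an out-star, then $u(T)\le n+k-2$.
\end{theorem}

We use a stability argument. We first show that a tree with linearly many leaves and $u(T)\ge n+k-o(n)$ has almost all of its in-leaves at one vertex and almost all of its out-leaves at one vertex, and we determine the direction of almost all of its edges. We then find the structure of a tournament which avoids such a tree, and use this structure to embed the tree exactly.

Our methods owe much to~\cite{BM1,BM2} and to~\cite{LG}. From the former, we take the division of a tree into small pendant trees and a part with few leaves, and the use of short connecting paths in a median order. The fixed-point method for reserving vertices (Lemma~\ref{lem:reserve}) and the saving on branches with more than one vertex (Lemma~\ref{lem:spider}) are due to Liu and Gao~\cite{LG}. They used these to show that almost all the leaves of a near-extremal tree are adjacent to a bounded number of vertices. We include proofs of both lemmas, so that Theorem~\ref{thm:many} does not depend on~\cite{LG}. The new steps are an extension theorem for arbitrary subtrees (Theorem~\ref{thm:extend}), the description of near-extremal trees (Theorem~\ref{thm:stab}), and the exact embedding (Section~\ref{sec:exact}).

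Section~\ref{sec:prelim} contains our notation, a fuller outline, and the tools we need.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $x\to y$ for an edge directed from $x$ to $y$. The out- and in-neighbourhoods of $x$ are $N^+(x)$ and $N^-(x)$, with sizes $d^+(x)$ and $d^-(x)$, and $e(X,Y)$ counts the edges directed from $X$ to $Y$. Degrees and leaves of an oriented forest are those of its underlying graph. A leaf $y$ is an \emph{out-leaf} of $x$ if $x\to y$, and an \emph{in-leaf} of $x$ if $y\to x$. A \emph{source} has no in-neighbours and a \emph{sink} has no out-neighbours. The \emph{excess} of $T$ is
\[
\xi(T)=u(T)-|T|.
\]

All trees are oriented and non-empty. We picture a rooted tree with its root at the top; the words `child', `below' and `downward' refer to this picture, and not to the directions of the edges. A tree is attached to $S$ \emph{by an out-edge} if it is joined to $S$ by one edge, which points away from $S$. The \emph{dual} of a statement is obtained by reversing all edges.

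We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$, and we ignore rounding where it has no effect. Asymptotic notation refers to $n\to\infty$. In Sections~\ref{sec:stab} and~\ref{sec:exact}, all objects belong to sequences indexed by an infinite set of integers $n$. By passing to a subsequence, we may then assume that any given non-negative quantity is either $o(n)$ or $\Omega(n)$.

\subsection{Proof outline}

In Section~\ref{sec:extend}, we show that, for any subtree $S$ of $T$, the difference $\xi(T)-\xi(S)$ is at most the number of leaves outside $S$, up to an error of $o(n)$. To do this, we reserve vertices for $T-V(S)$ which will serve however $S$ is embedded in the rest of the tournament.

Consequently, if $\xi(T)\ge k-o(n)$, then no subtree of $T$ can be embedded with a linear saving. In Section~\ref{sec:stab}, we use this to find the structure of $T$. The main point is that $b$ out-leaves of a vertex $q$ require a reserve of about $2b$ vertices, but occupy only half of it. Other branches attached by out-edges can be steered into the remaining half at no cost. In a near-extremal tree, therefore, almost every vertex other than these leaves has a directed path to $q$.

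In Section~\ref{sec:exact}, we take a median order of a tournament avoiding $T$, and let $B$ be its last $2d^+(q)-1$ vertices. We show that $B$ induces an almost regular tournament with few edges leaving it. If each earlier vertex sends edges to most of $B$, then an exact theorem for arborescences gives a copy of $T$. Otherwise, some earlier vertex has many in-neighbours in $B$. We embed $q$ there, and these in-neighbours provide a linear number of spare vertices.

\subsection{Tree embedding results}

A non-empty forest with $k$ leaves is a spanning subgraph of a tree with at most $k+2$ leaves, so bounds for trees give bounds for forests. We use this without comment.

\begin{theorem}[El Sahili~\cite{ES}]\label{thm:3n}
Every oriented forest $F$ satisfies $u(F)\le3|F|$.
\end{theorem}

Embedding components one at a time gives the following corollary.

\begin{corollary}\label{cor:greedy}
Let $F$ be an oriented forest with components $F_1,\dots,F_r$, and let $Z_1,\dots,Z_r$ be sets of at least $3|F|$ vertices in a tournament. Then there is a copy of $F$ with $F_i$ in $Z_i$ for each $i$.
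\end{corollary}

\begin{theorem}[{\cite[Theorem~1.1]{BM1}}]\label{thm:few}
There is a constant $C$ such that $\xi(T)\le Ck$ for each tree $T$ with $k$ leaves.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{BM2}}]\label{thm:degree}
For each $\alpha>0$, there exist $c>0$ and $n_0$ such that each tree $T$ with $n\ge n_0$ vertices and maximum degree at most $cn$ has $\xi(T)\le\alpha n$.
\end{theorem}

An \emph{in-arborescence} is a rooted tree whose edges all point towards the root.

\begin{theorem}[{\cite[Theorem~12]{DH}}]\label{thm:arb}
Each in-arborescence $T$ with $\sigma$ sources has $u(T)\le|T|+\sigma-1$.
\end{theorem}

The last result is needed only to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:many}.

\begin{theorem}[{\cite[Theorem~1.1]{LG}}]\label{thm:LG}
There is a constant $C$ such that each tree $T$ with $k\ge2$ leaves and $n\ge Ck$ vertices has $u(T)\le n+k-2$.
\end{theorem}

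\subsection{Median orders}

A \emph{median order} of a tournament is an ordering of its vertices with as many forward edges as possible. These were first applied to tree embeddings by Havet and Thomass\'e~\cite{HaT}. Each interval of a median order is a median order of the tournament it induces. By considering the move of a single vertex, we also have the following.
\begin{enumerate}[label=\textbf{M}]
\item\label{M} Each vertex sends edges to at least half of any interval immediately after it, and receives edges from at least half of any interval immediately before it.
\end{enumerate}
In particular, for $t\in\mathbb N$, a tournament has at most $2t$ vertices with out-degree below $t$, and at most $2t$ with in-degree below $t$. We use this to move branches from one part of a tournament into another.

\begin{lemma}\label{lem:split}
Let $t\in\mathbb N$, and let $X\cup Y$ partition the vertices of a tournament. Among the vertices with in- and out-degree at least $|X|-t$, all but at most $12t$ have at least $t$ in-neighbours and at least $t$ out-neighbours in $Y$.
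\end{lemma}

\begin{proof}
Consider the vertices with out-degree at least $|X|-t$ but fewer than $t$ out-neighbours in $Y$. At most $2t$ of them lie in $Y$. Those in $X$ have fewer than $2t$ in-neighbours in $X$, so there are at most $4t$ of them. The dual bound completes the proof.
\end{proof}

The next lemma provides connecting paths, in the manner of~\cite[Section~5]{BM2}.

\begin{lemma}\label{lem:link}
Let $1/n\ll\rho\ll\gamma\le1$, and let $v_1,\dots,v_N$ be a median order of a tournament, where $N\le4n$. There is a set $U$ of at most $\gamma n$ vertices such that, whenever $j-i\ge\gamma n$, there are at least $\rho n$ internally disjoint directed paths of length $3$ from $v_i$ to $v_j$ with interior in $U\cap\{v_{i+1},\dots,v_{j-1}\}$.
\end{lemma}

\begin{proof}
By~\cite[Lemma~2.9]{BM1}, a median order on $h$ vertices has a directed path of length 3 from its first to its last vertex avoiding any given set of at most $(h-8)/6$ other vertices. Applied repeatedly to $v_i,\dots,v_j$, this gives at least $\gamma n/13$ internally disjoint paths. Put each vertex in $U$ independently with probability $\gamma/8$. By Chernoff's bound and a union bound, $U$ has the required properties with high probability.
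\end{proof}

\subsection{Probabilistic results}

We use McDiarmid's inequality~\cite{McD}: if $X$ is a function of $N$ independent variables, and changing any one of them changes $X$ by at most 1, then $\mathbb P(|X-\mathbb EX|\ge t)\le2\exp(-2t^2/N)$ for all $t>0$. Together with a fixed-point argument, it gives the following lemma of Liu and Gao (see~\cite[Lemmas~2.2 and~3.2]{LG}).

\begin{lemma}\label{lem:reserve}
Let $n$ be large, let $V$ be a set, and let $0\le M\le|V|\le4n$. For each $v\in V$, let $h_v$ be a real function on the subsets of $V$ which changes by at most $1$ when an element is added. Then there is a set $B\subseteq V$ with $\big||B|-M\big|\le n^{2/3}$ and
\[
h_v(B)\ge h_w(B)-2n^{2/3}\qquad\text{for all }v\notin B\text{ and }w\in B.
\]
\end{lemma}

\begin{proof}
Let $K=\{\mathbf p\in[0,1]^V:\sum_vp_v=M\}$. For $\mathbf p\in K$, let $B_{\mathbf p}$ contain each $v$ independently with probability $p_v$, and define a continuous map $g:K\to\mathbb R^V$ by $g_v(\mathbf p)=\mathbb Eh_v(B_{\mathbf p})$. Let $\pi$ be the nearest-point projection onto $K$. Brouwer's theorem gives $\mathbf p\in K$ with $\mathbf p=\pi(\mathbf p-g(\mathbf p))$, which means that $\langle g(\mathbf p),\mathbf p'-\mathbf p\rangle\ge0$ for all $\mathbf p'\in K$. Moving a little weight from $w$ to $v$ shows that $g_v(\mathbf p)\ge g_w(\mathbf p)$ whenever $p_v<1$ and $p_w>0$. These two conditions hold almost surely for all $v\notin B_{\mathbf p}$ and $w\in B_{\mathbf p}$. Finally, by McDiarmid's inequality, with high probability $|B_{\mathbf p}|$ and all the $h_v(B_{\mathbf p})$ are within $n^{2/3}$ of their expectations.
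\end{proof}

Taking $h_v(B)=|N^+(v)\cap B|$ gives the following.

\begin{corollary}\label{cor:half}
Let $n$ be large, let $G$ be a tournament, and let $2n^{2/3}\le M\le|G|\le4n$. There is a set $B\subseteq V(G)$ with $\big||B|-M\big|\le n^{2/3}$ such that each vertex outside $B$ has at least $D-2n^{2/3}$ out-neighbours in $B$, where $D\ge(|B|-1)/2$ is the maximum out-degree of $G[B]$.
\end{corollary}

\section{Theorem~\ref{thm:many}: extending a subtree}\label{sec:extend}

In this section, we prove the following result.

\begin{theorem}\label{thm:extend}
Let $T$ be a tree with at most $n$ vertices, and let $S$ be a subtree of $T$. Suppose that $\lambda$ leaves of $T$ lie outside $S$, and that $\mu$ components of $T-V(S)$ have more than one vertex. Then, uniformly in $S$ and $T$,
\[
\xi(T)\le\xi(S)+\lambda-\mu/10+o(n).
\]
\end{theorem}

When $S$ has small maximum degree, this is close to~\cite[Theorem~3.3]{LG}. Taking $S$ to be one vertex recovers the asymptotic bound of~\cite{BM2}: each forest $F$ with at most $n$ vertices and $\ell$ leaves satisfies
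\begin{equation}\label{eq:asym}
u(F)\le|F|+\ell+o(n).
\end{equation}
We treat short pendant paths in Section~\ref{sec:paths} and extensions with few leaves in Section~\ref{sec:few}, and then combine the two.

\subsection{Attaching short paths}\label{sec:paths}

Fix an oriented path $Q$ with $s$ vertices, and call one of its ends the first vertex. Let $\kappa=2$ if $s=1$, and $\kappa=s+0.9$ otherwise. We begin by attaching many copies of $Q$ to a vertex of our choice. This is essentially a case of~\cite[Lemma~3.1]{LG}, for which we give a different proof.

\begin{lemma}\label{lem:spider}
If $m$ is large in terms of $s$, then each tournament $G$ with at least $\kappa m+4s^2$ vertices has a vertex $v$ such that $G-v$ contains $m$ disjoint copies of $Q$ with first vertices in $N^+(v)$.
\end{lemma}

\begin{proof}
If $s=1$, take $v$ with maximum out-degree. Otherwise, let $d=s-1$. We may assume that $G$ has exactly $N=sm+\lceil0.9m\rceil+3s^2\le(d+2)m$ vertices. Define
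\[
f(t)=\frac1{0.9m+dt}\qquad\text{and}\qquad\Phi(h)=f(0)+\int_0^hf(t)\,dt=\frac1{0.9m}+\frac1d\ln\Big(1+\frac{dh}{0.9m}\Big).
\]
Then $f$ is convex and decreasing, while $\Phi$ is concave and increasing. As
\[
1+\tfrac59d(d+2)\le1+d+\tfrac12d^2+\tfrac16d^3<e^d
\]
and $m$ is large, we have $\Phi(N/2)\le1$. In a tournament $H$, any $j$ out-degrees sum to at least $\binom j2$, so the out-degree sequence is majorised by $(0,1,\dots,|H|-1)$. By Karamata's inequality,
\begin{equation}\label{eq:kar}
\sum_{w\in V(H)}f(d_H^+(w))\le\sum_{i=0}^{|H|-1}f(i)\le\Phi(|H|).
\end{equation}

Let $\diamond=+$ if the first vertex of $Q$ is an out-neighbour of the second, and $\diamond=-$ otherwise. For $w\to v$, let $c(w,v)=|N^\diamond(w)\cap N^+(v)|$. We claim that some $v$ satisfies
\begin{equation}\label{eq:codeg}
\sum_{w\in N^-(v)}f(c(w,v))\le1.
\end{equation}
If $\diamond=+$, then $c(w,v)$ is the out-degree of $v$ in $G[N^+(w)]$. By~\eqref{eq:kar}, the average of the left side of~\eqref{eq:codeg} over $v$ is at most $N^{-1}\sum_w\Phi(d^+(w))\le\Phi(N/2)$. If $\diamond=-$, take $v$ with maximum out-degree. For $w\to v$, we have
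\[
d^+(v)\ge d^+(w)=1+d^+(v)-c(w,v)+|N^+(w)\cap N^-(v)|,
\]
so $c(w,v)$ exceeds the out-degree of $w$ in $G[N^-(v)]$. As $d^-(v)\le N/2$, again~\eqref{eq:kar} gives~\eqref{eq:codeg}.

List $N^-(v)$ as $w_1,w_2,\dots$ so that $c_j=c(w_j,v)$ is non-decreasing. By~\eqref{eq:codeg}, $jf(c_j)\le1$, so $c_j\ge(j-0.9m)/d$. Discard the vertices $w_j$ with $j\le j_0:=\lceil0.9m\rceil+3d^2$. Let $Q'$ be $Q$ without its first vertex. Using Theorem~\ref{thm:3n}, repeatedly remove a copy of $Q'$ from the $3d$ earliest remaining vertices in the list, until we have $m$ copies or fewer than $3d$ vertices remain.

For $j>j_0$, at most $(j-j_0)/d$ copies lie inside $\{w_1,\dots,w_j\}$. When a copy not inside this set is first chosen, fewer than $3d$ vertices of the set remain. Hence at most $(j-j_0)/d+3d\le c_j$ copies meet it. Taking the copies in the order of their first vertices in the list, we can therefore extend each to a copy of $Q$ using a new vertex of $N^+(v)$.

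If this gives fewer than $m$ copies of $Q$, then at most $j_0+3d$ vertices of $N^-(v)$ are unused. As long as we have fewer than $m$ copies, $N^+(v)$ then has at least $N-1-s(m-1)-j_0-3d=4s-1$ unused vertices, and Theorem~\ref{thm:3n} finds another copy there.
\end{proof}

We next allow each path to be attached to a different vertex, over whose image we have no control. The idea is to cut a reserved set into pieces of bounded size, and let each piece serve vertices with identical out-neighbourhoods in it.

\begin{lemma}\label{lem:paths}
Let $T$ be a tree with at most $n$ vertices, formed from a subtree $S$ by adding $m$ disjoint copies of $Q$, each attached to $S$ by an out-edge to its first vertex. Then $u(T)\le u(S)+\kappa m+o(n)$, where the error term depends only on $n$ and $Q$.
\end{lemma}

\begin{proof}
Fix $0<\alpha<1/20$, let $1/n\ll1/r\ll\eta\ll\alpha,1/s$, and put $L=\lceil(1+\alpha)\kappa r\rceil$. Let $G$ be a tournament with $u(S)+\kappa m+13\alpha n\le4n$ vertices. We show that $G$ contains $T$. By Corollary~\ref{cor:half}, there is a set $B_0$ of at most $8\alpha n$ vertices in which every other vertex has at least $3\alpha n$ out-neighbours. By Corollary~\ref{cor:greedy}, it suffices to embed $S$, together with all but at most $\alpha n/s$ of the paths, in $G'=G-B_0$.

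For a vertex $v$ and a sequence or set $\mathbf x$ of $L$ vertices, let $\nu_v(\mathbf x)$ be the largest number of disjoint copies of $Q$ among the vertices of $\mathbf x$ with first vertices in $N^+(v)$. Call $\mathbf x$ \emph{good for $v$} if $\nu_v(\mathbf x)\ge r$, and \emph{bad for $v$} otherwise.

We first show that each set $B$ of at least $\alpha n$ vertices contains a vertex for which at least $(1-\eta)|B|^L$ sequences in $B^L$ are good. Let $r'=\lceil(1+\alpha/2)r\rceil$, and choose $x_0,\dots,x_L\in B$ uniformly and independently. With probability at least $1/2$ they are distinct, and then Lemma~\ref{lem:spider} gives some $x_i$ for which $\nu_{x_i}$ is at least $r'$ on the other $L$ vertices. By symmetry and averaging, some $v\in B$ has $\mathbb P(\nu_v(\mathbf x)\ge r')\ge1/(2L+2)$ for uniformly random $\mathbf x\in B^L$. McDiarmid's inequality gives
\[
\mathbb P\big(|\nu_v-\mathbb E\nu_v|\ge\alpha r/4\big)\le2\exp\Big(-\frac{\alpha^2r^2}{8L}\Big)<\min\Big\{\eta,\frac1{2L+2}\Big\}.
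\]
Thus $\mathbb E\nu_v\ge r+\alpha r/4$, and so $\mathbb P(\nu_v<r)\le\eta$, as required.

Apply Lemma~\ref{lem:reserve} to $V(G')$ with $M=\kappa m+4\alpha n$, where $h_v(B)$ is the number of sequences in $B^L$ which are good for $v$, divided by $L(4n)^{L-1}$. We get a set $B$ of size $M+o(n)$ such that, for each $v\in V(G')\setminus B$, at most $2\eta|B|^L$ sequences in $B^L$ are bad. A uniformly random $L$-subset of $B$ is therefore bad for $v$ with probability at most $3\eta$.

As $|G'-B|\ge u(S)$, we can embed $S$ in $G'-B$. Let $v_i$ be the image of the vertex to which the $i$th path is attached. Put $J=\lceil m/r\rceil$, so that $JL\le\kappa m+3\alpha n\le|B|$. A random choice gives disjoint $L$-sets $X_1,\dots,X_J\subseteq B$ with at most $3\eta mJ$ pairs $(i,j)$ for which $X_j$ is bad for $v_i$.

We now attach $r$ paths at a time, using one set $X_j$ at each step. Suppose that more than $\alpha n/s\ge\alpha m$ paths remain. Then more than $\alpha J$ of the sets are unused, so some unused $X_j$ is bad for $v_i$ for at most $3\eta m/\alpha\le\alpha n/(2s)$ indices $i$. It is thus good for $v_i$ for at least $\alpha n/(2s)\ge2^Lr$ remaining indices. For some $r$ of these, the sets $N^+(v_i)\cap X_j$ coincide, and so the corresponding $r$ paths can all be embedded in $X_j$. We continue until at most $\alpha n/s$ paths remain.
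\end{proof}

\subsection{Attaching trees with few leaves}\label{sec:few}

\begin{lemma}\label{lem:fewext}
Let $1/n\ll\eta\ll\alpha\le1$. Let $T$ be a tree with at most $n$ vertices, and let $S$ be a subtree containing all but at most $\eta n$ of its leaves. Then $\xi(T)\le\xi(S)+\alpha n$.
\end{lemma}

\begin{proof}
Root $T$ in $S$. At most $2\eta n$ vertices outside $S$ have degree other than 2. Hence the edges outside $S$ split into at most $2\eta n$ downward paths whose interior vertices have degree 2. In each such path $x_0x_1x_2\ldots$ of length at least 5, choose a subpath, called a \emph{link}, as follows. If $x_1x_2x_3x_4$ is directed, in either direction, it is the link. Otherwise, $x_2$ or $x_3$ is a source or a sink, and the link is the path of length 4 centred at such a vertex.

Let $K$ be the component containing $S$ after the interiors of all the links are deleted. Then $|K|-|S|\le8\eta n$. From now on, consider only the links whose top vertex is in $K$, and let $F$ be the forest obtained from $T$ by deleting $K$ and the interiors of these links. There is one component of $F$ below each link, and it contains a leaf of $T$. Thus there are at most $\eta n$ links, and $F$ has at most $2\eta n$ leaves. Let $F^+$ consist of the components whose link is directed away from $K$, and let $F^-$ consist of the others.

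Put $\gamma=\alpha/12$ and let $\eta\ll\rho\ll\gamma$. Take a median order of a tournament $G$ with $|T|+\xi(S)+\alpha n\le4n$ vertices, and take $U$ from Lemma~\ref{lem:link}. Divide $V(G)\setminus U$ into consecutive blocks
\[
J_0,\ V^-,\ J_1,\ V^0,\ J_2,\ V^+,\ J_3,
\]
where $|V^0|=u(S)$, $|V^\pm|=|F^\pm|+\gamma n$, and $|J_i|\ge2\gamma n$ for each $i$. Embed $S$ in $V^0$ and, by Theorem~\ref{thm:few}, embed $F^\pm$ in $V^\pm$. By the choice of $U$, each vertex of $V^0$ has at least $\rho n$ in-neighbours and $\rho n$ out-neighbours in $U$ within distance $\lceil\gamma n\rceil$ in the order. Use these and Corollary~\ref{cor:greedy} to extend the copy of $S$ to a copy of $K$.

It remains to embed the links, which we do one at a time in $U$. At most $11\eta n$ vertices of $U$ are ever used. The copy of $K$ lies at least $\gamma n$ places after $V^-$ and before $V^+$, so each directed link can be found by the choice of $U$. For any other link, the images of both ends have at least $\rho n$ in- and out-neighbours in $U$. Choose disjoint pairs $\{x,x'\}$ and $\{y,y'\}$ of unused vertices from the appropriate neighbourhoods of the two ends. By duality, suppose that the centre of the link is a sink, and label the pairs so that $x'\to x$ and $y'\to y$. Then either $x\to y\leftarrow y'$ or $x'\to x\leftarrow y$, and this completes the link.
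\end{proof}

\subsection{Proof of Theorem~\ref{thm:extend}}

\begin{proof}
Fix $0<\alpha\le1$ and let $1/n\ll1/M\ll\alpha$. Root $T$ in $S$. Let $S'$ be the subtree consisting of $S$ and each vertex with more than $M$ vertices at or below it. At most $n/M$ leaves of $S'$ lie outside $S$, so Lemma~\ref{lem:fewext} gives $\xi(S')\le\xi(S)+\alpha n$.

Each component of $T-V(S')$ has at most $M$ vertices, and at least $\mu-n/M$ of them have more than one vertex. Partition each component into a list of downward paths ending at leaves of $T$, where the first path starts at the top of the component and each later path hangs from an earlier one. In total there are at most $\lambda$ paths, and at least $\mu-n/M$ have more than one vertex.

Group the paths by their position in the list, their length and orientation, and the direction of the edge attaching them. The number of groups is bounded in terms of $M$. Add the groups to $S'$ in order of position, applying Lemma~\ref{lem:paths} or its dual to each. Up to a total error of $o(n)$, each one-vertex path adds at most 1 to the excess, and each other path adds at most $0.9$. Hence $\xi(T)\le\xi(S)+\lambda-\mu/10+2\alpha n$.
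\end{proof}

\section{Theorem~\ref{thm:many}: the structure of near-extremal trees}\label{sec:stab}

We now describe the trees for which the bound~\eqref{eq:asym} could be tight.

\begin{theorem}\label{thm:stab}
Let $T$ be an $n$-vertex tree with $k$ leaves and $\xi(T)\ge k-o(n)$. Let $p$ be a vertex with the largest number, $a$, of in-leaves, and let $q$ be a vertex with the largest number, $b$, of out-leaves. Then the following hold.
\begin{enumerate}[label=\textup{\textbf{A\arabic*}}]
\item\label{A1} $k=a+b+o(n)$.
\item\label{A2} If $b=\Omega(n)$, then $n-b-o(n)$ vertices have a directed path to $q$.
\item\label{A3} If $a=\Omega(n)$, then $n-a-o(n)$ vertices have a directed path from $p$.
\end{enumerate}
\end{theorem}

The key step is to show that a set reserved for out-leaves has room for other branches as well.

\begin{lemma}\label{lem:free}
Let $T$ be a tree with at most $n$ vertices. Suppose it is formed from a subtree $S$ by adding $b=\Omega(n)$ out-leaves at a vertex $q$, and attaching each component of a forest $F$ to $S$ by an out-edge. If $|F|\le b/1000$ and $F$ has $o(n)$ components, then $u(T)\le u(S)+2b+o(n)$.
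\end{lemma}

\begin{proof}
Let $f=b/1000$, let $z$ be the number of components of $F$, and root each component at its vertex adjacent to $S$. Let $G$ be a tournament with $u(S)+2(b+z)+7n^{2/3}$ vertices. Take $B$ and $D$ from Corollary~\ref{cor:half} with $M=2(b+z)+6n^{2/3}$. Each vertex outside $B$ then has at least $D-2n^{2/3}\ge b+z$ out-neighbours in $B$. Embed $S$ in $G-B$, let $v$ be the image of $q$, and put $X=N^+(v)\cap B$ and $Y=B\setminus X$.

If $|X|\ge b+f$, attach $F$ within $B$ by Corollary~\ref{cor:greedy}, and then embed the $b$ leaves in $X$. Suppose therefore that $|X|<b+f$, so that $b\le D\le b+f+o(n)$. Let $t=20f$. In $G[B]$, each in-degree is at least $|B|-1-D\ge|X|-t$. Moreover,
\[
\sum_{w\in B}\big(D-d^+_{G[B]}(w)\big)=|B|\Big(D-\frac{|B|-1}2\Big)\le(2+o(1))bf.
\]
All the terms are non-negative, and a vertex with out-degree below $|X|-t$ contributes at least $19f$. There are thus at most $b/9$ such vertices. By Lemma~\ref{lem:split}, all but at most $b/9+12t<b/2$ vertices of $B$ have at least $t$ in-neighbours and $t$ out-neighbours in $Y$.

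We can therefore embed the $z$ roots at distinct vertices of $B$ with this property, each in the required out-neighbourhood. As $t-z\ge3f$, Corollary~\ref{cor:greedy} then embeds the rest of $F$ in $Y$. At least $|X|-z\ge b$ vertices of $X$ remain for the leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $L$ be the set of leaves of $T$. By Theorem~\ref{thm:extend}, uniformly over all subtrees $S$,
\begin{equation}\label{eq:tight}
\xi(S)\ge|L\cap V(S)|+\mu(S)/10-o(n),
\end{equation}
where $\mu(S)$ counts the components of $T-V(S)$ with more than one vertex. Taking $|S|=1$ shows that each vertex has $o(n)$ neighbours outside $L$. This implies the following.
\begin{enumerate}[label=\textbf{B}]
\item\label{B} If $L'\subseteq L$ and each vertex has $o(n)$ neighbours in $L'$, then $|L'|=o(n)$.
\end{enumerate}
Indeed, $S=T-(L\setminus L')$ has maximum degree $o(n)$. Hence $\xi(S)=o(n)$, by Theorem~\ref{thm:degree} if $|S|=\Omega(n)$ and by Theorem~\ref{thm:3n} if $|S|=o(n)$, and we can apply~\eqref{eq:tight}. In particular, choosing one leaf at each vertex adjacent to a leaf shows that there are only $o(n)$ such vertices.

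For a vertex $x$, let $A_x$ be the set of vertices with a directed path to $x$, including $x$. Then $T[A_x]$ is a subtree, to which each component of $T-A_x$ is attached by an out-edge.

\begin{claim}\label{clm:anc}
If $x$ has $b'=\Omega(n)$ out-leaves, then the components of $T-A_x$ with more than one vertex have $o(n)$ vertices in total.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:anc}]
Each of these components contains a leaf of $T$ and its neighbour, so there are $o(n)$ of them. Suppose that they have $\Omega(n)$ vertices in total. Deleting vertices furthest from $x$ one at a time, reduce their union to a forest $F$ with $|F|=\Omega(n)$ and $|F|\le b'/1000$. Let $S_0$ be the smallest subtree containing $x$ and the vertices of $A_x$ adjacent to $F$. It has $o(n)$ leaves, so $\xi(S_0)=o(n)$ by Theorem~\ref{thm:few}. Form $S$ by adding $F$ and the out-leaves of $x$ to $S_0$. Lemma~\ref{lem:free} gives $\xi(S)\le b'-|F|+o(n)$, contradicting~\eqref{eq:tight}.
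\end{proof}

Suppose that distinct vertices $x$ and $y$ each have $\Omega(n)$ out-leaves. As $T$ is acyclic, we may assume that $y\notin A_x$. Then $y$ and its out-leaves lie in one component of $T-A_x$, contradicting Claim~\ref{clm:anc}. Thus each vertex other than $q$ has $o(n)$ out-leaves and, dually, each vertex other than $p$ has $o(n)$ in-leaves. Now~\ref{B} gives~\ref{A1}.

The one-vertex components of $T-A_q$ are out-leaves, and by~\ref{A1} there are $b+o(n)$ of them. Hence Claim~\ref{clm:anc} gives~\ref{A2}, and~\ref{A3} is its dual.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:many}}\label{sec:exact}

Suppose that Theorem~\ref{thm:many} fails. Then there is a sequence of $n$-vertex trees $T$ with $k=\Omega(n)$ leaves, none an in-star or an out-star, and of $(n+k-2)$-vertex tournaments $G$, such that $G$ contains no copy of $T$. Take $p,q,a,b$ from Theorem~\ref{thm:stab}. By~\ref{A1} and duality, we may assume that $b=\Omega(n)$.

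Root $T$ at $q$, and let $d=d_T^+(q)$. For $\diamond\in\{+,-\}$, let $T^\diamond$ be the subtree formed by $q$ and the components of $T-q$ meeting $N_T^\diamond(q)$. Let $A\subseteq V(T^-)$ be the set of vertices with a directed path to $q$, including $q$. By~\ref{A2},
\[
|T^+|=b+o(n),\qquad d=b+o(n),\qquad|T^-|=|A|+o(n)=n-b+o(n).
\]

Fix a median order of $G$. Let $B$ be the set of its last $2d-1$ vertices, and let $P=V(G)\setminus B$. If the in-arborescence $T[A]$ has $\sigma$ sources, then $n+k\ge|A|+\sigma+2d$. Indeed, if $A\ne\{q\}$, then $n\ge|A|+d$, and there are distinct leaves at or below the $\sigma$ sources and the $d$ out-neighbours of $q$. If $A=\{q\}$, then $k\ge d$, and $n\ge d+2$ because $T$ is not an out-star. Thus $B$ is well defined, and Theorem~\ref{thm:arb} and~\ref{A1} give
\begin{equation}\label{eq:P}
|P|\ge u(T[A])\qquad\text{and}\qquad|P|=|T^-|+a+o(n).
\end{equation}

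If $a=\Omega(n)$, then $A$ contains some in-leaf of $p$, so $p\in A$. By~\ref{A2} and~\ref{A3}, the directed path from $p$ to $q$ then has at least $n-a-b-o(n)$ vertices. Passing to a subsequence, we may therefore assume that $T$ is of one of the following two types.
\begin{itemize}
\item $T$ is \emph{short}: $a=\Omega(n)$ and $n=a+b+o(n)$. Here $|P|=2a+o(n)$ and $|G|=2a+2b+o(n)$.
\item $T$ is \emph{long}: either $a=o(n)$, or $a=\Omega(n)$ and the directed path from $p$ to $q$ has length $\Omega(n)$.
\end{itemize}

\subsection{The structure of the tournament}

We first show that, for long trees, $T^-$ can be embedded with a prescribed root if there is a linear amount of spare room.

\begin{claim}\label{clm:minus}
Suppose that $T$ is long. Let $H$ be a subtournament of $G$, and let $R,Z\subseteq V(H)$ be such that all of $R$ precedes all of $Z$ in some median order of $H$. Suppose that $|R|\ge|P|+\Omega(n)$, that $|Z|=\Omega(n)$, and that $Z\subseteq N^-(v)$ for some $v\in V(G)\setminus R$. Then $G[V(H)\cup\{v\}]$ contains a copy of $T^-$ with $q$ at $v$ and all but $o(n)$ vertices in $R$.
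\end{claim}

\begin{proof}
Call a vertex of $A\setminus\{q\}$ \emph{plain} if it has in- and out-degree 1 in $T$. Apart from the in-leaves of $p$, only $o(n)$ vertices of $T^-$ are not plain. Indeed, $o(n)$ of its vertices lie outside $A$ or have a child outside $A$, and, by~\ref{A1}, it has $o(n)$ other leaves and $o(n)$ vertices of degree at least 3. Each maximal path of plain vertices has its own non-plain vertex immediately below it, and at most one of these is an in-leaf of $p$. Hence there are $o(n)$ such paths.

On each of these paths with at least three vertices, mark the second and third vertices from the top. Let $K$ be the component containing $q$ after the marked vertices are deleted from $T^-$. Then $K$ contains $N_T^-(q)$, and has at most two vertices from each of the paths. If $a=\Omega(n)$, then the path from $p$ to $q$ has a marked vertex, so $K$ contains no in-leaf of $p$. Therefore $|K|=o(n)$. The rest of $T^-$ consists of $o(n)$ trees, each joined to $K-q$ by a path of length 3 directed towards $K$. Their union $F$ has at most $a+o(n)$ leaves, so $u(F)\le|P|+o(n)$ by~\eqref{eq:asym} and~\eqref{eq:P}.

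Fix $\gamma>0$ with $|R|\ge|P|+2\gamma n$ and $|Z|\ge3\gamma n$, and apply Lemma~\ref{lem:link} to $H$ to get $U$. Embed $F$ in $R\setminus U$, embed $q$ at $v$, and embed $K-q$ in the last $\gamma n$ vertices of $Z\setminus U$. The copy of $K-q$ lies at least $\gamma n$ places after $R$, so the $o(n)$ joining paths can be found greedily through $U\setminus\{v\}$.
\end{proof}

\begin{claim}\label{clm:low}
For each fixed $\gamma>0$, only $o(n)$ vertices of $B$ have out-degree at least $b+\gamma n$ in $G$.
\end{claim}

\begin{proof}
Otherwise, after passing to a subsequence and decreasing $\gamma$, there are at least $3\gamma n$ such vertices. Let $W$ consist of the last $\gamma n$ of them. We find a copy of $T$, which is a contradiction.

Suppose first that $T$ is long. Take $v\in W$. It is preceded by $|P|+t$ vertices for some $t\ge2\gamma n$, and so, by~\ref{M}, it has at least $b-1-t/2$ later out-neighbours. We can thus choose $X\subseteq N^+(v)$ of size $b+\gamma n/4$ with at most $t/2+\gamma n/4+1$ vertices before $v$. Let $I$ be the interval of $\gamma n/4$ vertices immediately before $v$, let $Z=N^-(v)\cap I$, and let $R$ consist of the vertices before $I$ which are not in $X$. Then $|Z|\ge\gamma n/8$ and
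\[
|R|\ge|P|+t/2-\gamma n/2-1\ge|P|+\gamma n/2-1.
\]
Claim~\ref{clm:minus} gives a copy of $T^-$ with $q$ at $v$ which leaves $b+\Omega(n)$ vertices of $X$ unused. Embed $T^+-q$ in these, with the $b$ out-leaves of $q$ last, to get a copy of $T$.

Now suppose that $T$ is short. Each vertex in $W$ has out-degree at least $b+\gamma n$ and, by~\ref{M}, in-degree at least $a+\gamma n/2$. Let $S$ be obtained from $T$ by deleting the in-leaves of $p$ and the out-leaves of $q$, so that $|S|=o(n)$. It suffices to embed $S$ with $p$ and $q$ at vertices $x,y\in W$, respectively, such that
\begin{equation}\label{eq:hall}
|N^-(x)\cup N^+(y)|\ge a+b+\Omega(n),
\end{equation}
for then Hall's theorem allows us to restore the deleted leaves.

Suppose that there is a set $W'\subseteq W$ of at least $|W|/2$ vertices with out-degree at least $(|G|-1)/2$. A middle vertex $y$ in a median order of $G[W']$ has $\Omega(n)$ in- and out-neighbours in $W'$. Let $Z=N^-(y)\cap W'$, and let $Z'$ be the set of vertices in $Z$ with at least $|Z|/4$ in-neighbours in $Z$. Then $|Z'|=\Omega(n)$. Embed $q$ at $y$, the components of $S-q$ lying in $T^-$ in $Z'$, and the other components in $N^+(y)$. If $p=q$, then the left side of~\eqref{eq:hall} is $|G|-1$. Otherwise $x\in Z'$, and it is at least $(|G|-1)/2+|Z|/4$. Either way,~\eqref{eq:hall} holds.

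If there is no such $W'$, then at least half of the vertices of $W$ have in-degree at least $(|G|-1)/2$. As there is a directed path from $p$ to $q$, the dual argument applies, with $p$ embedded first.
\end{proof}

The average out-degree in $G[B]$ is $d-1=b+o(n)$. Comparing this with Claim~\ref{clm:low} gives the following two properties.
\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} $e(B,P)=o(n^2)$.
\item\label{C2} All but $o(n)$ vertices of $G[B]$ have in- and out-degree $b+o(n)$ in $G[B]$.
\end{enumerate}

\subsection{Completing the embedding}

We can now embed $T^+$ from any vertex of $P$, even one with exactly $d$ out-neighbours.

\begin{claim}\label{clm:plus}
Let $v\in P$ have $\beta$ out-neighbours in $B$. Then there is a copy of $T^+$ with $q$ at $v$ and all other vertices after $v$, which uses $o(n)$ in-neighbours of $v$ and at most $\max\{0,b-\beta\}+o(n)$ vertices of $P$.
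\end{claim}

\begin{proof}
Let $X$ and $Y$ be the sets of out- and in-neighbours of $v$, respectively, which come after $v$. As $B\subseteq X\cup Y$, property~\ref{M} gives $|X|\ge|Y|$ and $|X|\ge d$. Let $F$ be the union of the components of $T^+-q$ with more than one vertex, so that $|F|=o(n)$. If $|X|\ge b+3|F|$, embed $F$ in $X$, and then embed the $b$ leaves in $X$, using vertices of $B$ whenever possible.

Otherwise, $|X|=b+o(n)$, so $X\cup Y$ consists of $B$ and $o(n)$ vertices of $P$. By~\ref{C2} and Lemma~\ref{lem:split} with $t=b/50$, at least $b/2$ vertices of $X$ have at least $t$ in-neighbours and $t$ out-neighbours in $Y$. Embed the neighbours of $q$ in $F$ at such vertices, and embed the rest of $F$ in $Y$ by Corollary~\ref{cor:greedy}. This uses exactly $d-b$ vertices of $X$, so at least $b$ remain for the leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
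We reach a contradiction by finding a copy of $T$ in each of three cases.

\medskip\noindent\textbf{Case 1: $a=\Omega(n)$ and $p=q$.}
Let $d'=d_T^-(q)$. As $n\ge d+d'+1$ and $k\ge d+d'$, we have $|G|\ge2d+2d'-1$. Thus the last vertex $v$ of $P$ is preceded by at least $2d'-1$ vertices. Claim~\ref{clm:plus} gives a copy of $T^+$ with $q$ at $v$ and its other vertices after $v$. Since $a=\Omega(n)$, the duals of all the claims in this section also hold, for the reverse of the same median order. The dual of Claim~\ref{clm:plus} gives a copy of $T^-$ with $p=q$ at $v$ and its other vertices before $v$. Together these form a copy of $T$.

\medskip\noindent\textbf{Case 2: each vertex of $P$ has at least $3b/2$ out-neighbours in $B$.}
By~\eqref{eq:P}, we can embed $T[A]$ in $P$. Each component of $T-A$ is attached by an out-edge, and, apart from the $b$ out-leaves of $q$, these components have $o(n)$ vertices in total. Attach the latter within $B$ by Corollary~\ref{cor:greedy}, and then attach the $b$ leaves within $B$.

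\medskip\noindent\textbf{Case 3: neither Case 1 nor Case 2 holds.}
Take $v\in P$ with $\beta<3b/2$ out-neighbours in $B$, and embed $T^+$ as in Claim~\ref{clm:plus}. Let $P'$ be the set of unused vertices in $P$, and let $Y$ be the set of unused in-neighbours of $v$ in $B$. Then
\[
|Y|=2b-\beta+o(n)=\Omega(n)\qquad\text{and}\qquad|P'|\ge|P|-|Y|/2-o(n).
\]

Take a new median order, of $H=G[P'\cup Y]$. Suppose that there are $h$ pairs $(y,w)\in Y\times P'$ with $y$ before $w$. Moving $P'$ in front of $Y$, while keeping the order within each set, gains at least $h-2e(B,P)$ forward edges. Hence $h=o(n^2)$ by~\ref{C1}. Let $R$ consist of all but the last $|Y|/4$ vertices of $H$, and let $Z=Y\setminus R$. Each vertex of $P'\setminus R$ follows at least $3|Y|/4$ vertices of $Y$, so $|P'\setminus R|=o(n)$. Therefore
\[
|Z|=|Y|/4-o(n)=\Omega(n)\qquad\text{and}\qquad|R|=|P'|+3|Y|/4\ge|P|+\Omega(n).
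\]

If $T$ is long, Claim~\ref{clm:minus} now completes the copy of $T$. If $T$ is short, then $p\ne q$, as Case~1 does not hold. Embed $T^--q$, except for the in-leaves of $p$, in $Z$; this forest has $o(n)$ vertices. By~\ref{M}, the image of $p$ has at least $|R|/2\ge a+\Omega(n)$ in-neighbours in $H$. We can thus add the $a$ in-leaves of $p$ to complete the copy of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C$ from Theorem~\ref{thm:LG}, and take $n_0\ge3$ from Theorem~\ref{thm:many} with $\varepsilon=1/C$. If $T$ is neither an in-star nor an out-star, then one of these two theorems gives $u(T)\le n+k-2$. Otherwise $n+k-1=2n-2$, and any tournament of this order has a vertex with out-degree at least $n-1$ and a vertex with in-degree at least $n-1$.
\end{proof}

\end{document}
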